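\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Typical stretch factors of pseudo-Anosov mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a surface of genus $g$ with $m$ punctures, where $3g-3+m\geq 2$, and choose any finite generating set of its mapping class group. We show that all but an exponentially small proportion of the elements of a large ball are pseudo-Anosov, with a stretch factor which is totally real, of degree $6g-6+2m$, and has hyperoctahedral Galois group. This answers a question of Margalit. The same holds in subgroups of finite index, in the Torelli group of a closed surface of genus $g\geq 3$, and for random walks without moment assumptions.
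\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $m$ punctures, and assume that $d=3g-3+m\geq 2$. The mapping class group $\Mod(S)$ acts on the space $\MF$ of measured foliations, whose dimension is $2d$. A pseudo-Anosov element rescales two of these foliations by $\lambda$ and $\lambda^{-1}$, where $\lambda>1$ is its \emph{stretch factor}.

Thurston \cite{T88} showed that $\lambda$ is an algebraic integer of degree at most $2d$. Strenner \cite{S17a} determined which degrees occur on a closed surface; they include all even numbers up to $6g-6$. In his problem list, Margalit \cite{Mar19} asks whether one degree is generic. Our purpose is to show that the maximal degree is generic, and to describe the resulting number field.

If $\lambda$ has degree $2d$, then its minimal polynomial is reciprocal. Its Galois group is then a subgroup of the hyperoctahedral group
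\[\cW=(\Z/2\Z)^d\rtimes \Sigma_d.\]
We call a mapping class \emph{full} if it is pseudo-Anosov and the minimal polynomial of its stretch factor has degree $2d$, has Galois group $\cW$, and has roots of pairwise distinct absolute values. The last condition forces all roots to be real.

A subgroup $\Gamma<\Mod(S)$ is \emph{rich in twists} if the simple closed curves $c$ for which $\Gamma$ contains a nontrivial power of the Dehn twist $T_c$ are dense in the sphere $\PMF$ of projective measured foliations. Subgroups of finite index have this property. So does the Torelli group of a closed surface, which is finitely generated for $g\geq 3$.

\begin{theo}\label{balls}
Let $\Gamma<\Mod(S)$ be finitely generated and rich in twists, for example $\Gamma=\Mod(S)$. Let $B(n)$ be the ball of radius $n$ in $\Gamma$ for an arbitrary finite generating set. Then there is $c>0$ such that for all large $n$,
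\[\sharp\{\phi\in B(n)\mid \phi\text{ is not full}\}\leq e^{-cn}\,\sharp B(n).\]
\end{theo}

That pseudo-Anosov elements are generic in every Cayley graph of $\Mod(S)$ is a theorem of Choi \cite{C24}. Ding and Yang \cite{DY26} recently obtained exponential genericity and growth gaps for arbitrary word metrics on acylindrically hyperbolic groups. These results are geometric, and they do not determine the degree of the stretch factor.

For random walks, genericity of pseudo-Anosov elements is due to Rivin \cite{R08} and Maher \cite{M11}. Gadre and Maher \cite{GM18} showed that their axes lie in the principal stratum. In this model we prove

\begin{theo}\label{walks}
Let $\mu$ be a probability measure on $\Mod(S)$ such that the semigroup generated by its support is a group which is rich in twists. Then there is $c>0$ such that $\mu^{*n}\{\phi\mid \phi\text{ is not full}\}\leq e^{-cn}$ for all large $n$.
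\end{theo}

The following is immediate.

\begin{cor}\label{trace}
In both models, outside a set of exponentially small probability, the trace field $\mathbb{Q}(\lambda+\lambda^{-1})$ is totally real of degree $3g-3+m$, its Galois closure has group $\Sigma_d$, and no Galois conjugate of $\lambda$ lies on the unit circle.
\end{cor}

Strenner \cite{S17b} raised the possibility that typical stretch factors are totally real. Numerical evidence pointed the other way. In experiments of Dunfield and Tiozzo with random braids of length about $25$, reported in \cite{SS15}, $94\%$ of the stretch factors had a conjugate on the unit circle. By Corollary \ref{trace}, for a fixed number of strands this proportion tends to zero with the length.

Earlier results on typical Galois groups concern the action on $H_1(S,\Z)$. They were obtained for random walks in \cite{R08,Ko08}, and for periodic orbits in strata of abelian differentials by Hamenst\"adt \cite{H14}. This action has $\pm\lambda$ as an eigenvalue only if the invariant foliations are orientable. Our method also extends the homological statement to word metric balls.

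\begin{theo}\label{homology}
Let $S$ be closed and let $\Gamma<\Mod(S)$ have finite index. For every finite generating set, all but an exponentially small proportion of the elements of $B(n)$ act on $H_1(S,\Z)$ with real eigenvalues and with Galois group $(\Z/2\Z)^g\rtimes\Sigma_g$.
\end{theo}

Our starting point is the main idea of \cite{H14}. The returns to a small flow box form a semigroup. Its monodromy is Zariski dense because quotients of its elements give transvections, and so it can be sieved. The difficulty in our setting is that the relevant matrices are only defined on this semigroup, and that a word metric ball carries no independence to which a sieve could be applied. We cover the group by combinatorial cubes in which the sieve applies to \emph{every} subcube. An entropy argument then shows that a set which is small in every subcube grows rapidly when a few coordinates are changed.

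\medskip\noindent
{\bf Plan of the paper:} Section \ref{zariski} constructs the semigroup and proves Zariski density. In Section \ref{galois} we sieve random products into which arbitrary fixed factors have been inserted. Section \ref{markers} locates such products in the curve graph, and Section \ref{random} deduces Theorem \ref{walks}. The cubes and the entropy argument appear in Section \ref{thin}. Theorems \ref{balls} and \ref{homology} are proved in Section \ref{counting}.

Throughout, $\Gamma$ is rich in twists and $\Gamma_0$ is a torsion free normal subgroup of $\Gamma$ of finite index. Then $\Gamma_0$ is rich in twists as well.

\section{Local Zariski density}\label{zariski}

In this section we attach a linear representation to a flow box in the principal stratum, and we show that its image is large.

Marked quadratic differentials are parametrized homeomorphically by the filling pairs $(F,G)$ of their vertical and horizontal measured foliations \cite{HM79,GM91}. Write $q(F,G)$ for the differential defined by such a pair. It is \emph{principal} if its zeros are simple and every puncture is a simple pole.

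For a principal differential $q$, let $H^-$ be the anti-invariant part of the first integral homology of the orientation double cover. This is a lattice of rank $2d$ with a nondegenerate intersection form. The periods of $\sqrt q$ over $H^-$ are local coordinates near $q$. Their real parts depend only on $F$, and they are local coordinates on $\MF$.

Thus $H^-$ is identified with a group $\Lambda(F,G)$ of germs at $F$ of functions on $\MF$, equipped with a skew form. Neither the group nor the form depends on the sign of $\sqrt q$. Both are unchanged if $G$ moves along a path for which $q(F,G)$ stays principal. Moreover,
\begin{equation}\label{natural}
\phi^*\Lambda(\phi F,\phi G)=\Lambda(F,G)\quad\text{for all }\phi\in\Mod(S),
\end{equation}
and this identification respects the forms.

Fix a principal differential, and choose small open balls $U^+,U^-\subset\PMF$ about its two foliations. We require that $q(F,G)$ is defined and principal whenever $[F]\in\overline{U^+}$ and $[G]\in\overline{U^-}$. In particular, these closures are disjoint. For small enough balls, the real parts of the periods define a homogeneous embedding $\Theta$ of the cone over $U^+$ onto an open subset of $V-\{0\}$, where $V={\rm Hom}(H^-,\mathbb{R})$. The space $V$ has a symplectic form $\omega$, dual to the intersection form, and it contains the lattice $V_\Z={\rm Hom}(H^-,\Z)$. Define the semigroups
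\[\cS=\{\phi\in\Mod(S)\mid \phi\overline{U^+}\subset U^+,\ \phi^{-1}\overline{U^-}\subset U^-\},\qquad \cS_0=\cS\cap\Gamma_0.\]

\begin{lemma}\label{rep}
There is a homomorphism $\rho:\cS\to Sp(V_\Z)$ with $\Theta\circ\phi=\rho(\phi)\Theta$. If the characteristic polynomial of $\rho(\phi)$ is irreducible, then $\phi$ is pseudo-Anosov and this polynomial is the minimal polynomial of its stretch factor.
\end{lemma}
\begin{proof}
Let $[F]\in U^+$ and $[G]\in U^-$. The pairs $(F,\phi^{-1}G)$ and $(\phi F,G)$ both lie over $U^+\times U^-$. By (\ref{natural}), near $F$ we have $\Theta\circ\phi=A\Theta$ for a unique $A\in Sp(V_\Z)$. The matrix $A$ is locally constant in $F$ and hence constant. This defines $\rho$.

Brouwer's theorem gives $[F]\in U^+$ and $[G]\in U^-$ which are fixed by $\phi$. Since $i(F,G)>0$, we have $\phi F=tF$ and $\phi G=t^{-1}G$ for some $t>0$. Then $t$ is an eigenvalue of the symplectic matrix $\rho(\phi)$, and so is $t^{-1}$. Irreducibility excludes $t=1$. Hence $\phi$ is pseudo-Anosov with stretch factor $t^{\pm1}$.
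\end{proof}

Pseudo-Anosov elements act on $\PMF$ with north-south dynamics. The group $\Gamma_0$ contains independent pseudo-Anosov elements, and its limit set contains every curve $c$ for which a nontrivial power of $T_c$ lies in $\Gamma_0$. So the limit set is $\PMF$. It follows that the pairs of attracting and repelling points of pseudo-Anosov elements of $\Gamma_0$ are dense in $\PMF\times\PMF$ (see \cite{MP89}).

For the whole mapping class group, the next statement is a form of the Zariski density theorem of \cite{BDGGS}. We need it for subgroups, and we adapt the transvection argument of \cite{H14}.

\begin{proposition}\label{dense}
There is a finite set $\Sigma\subset\cS_0$ such that $\rho(\Sigma)$ generates a Zariski dense subgroup of $Sp(V)$.
\end{proposition}
\begin{proof}
Let $c$ be a curve in $U^+$ such that some nontrivial power $T$ of $T_c$ lies in $\Gamma_0$, and let $[G]\in U^-$. The differential $q(c,G)$ consists of one vertical cylinder. Shearing this cylinder joins $q(c,G)$ to $q(c,T^{-1}G)$ through principal differentials with vertical foliation $c$. Hence (\ref{natural}) gives $T^*\Lambda(c,G)=\Lambda(c,G)$. In other words, there are $\tau\in Sp(V_\Z)$ and a neighborhood $O\subset U^+$ of $[c]$ such that $TO\subset U^+$ and $\Theta\circ T=\tau\Theta$ over $O$.

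Let $\hat c\in H^-$ be the preimage of the core curve, oriented upwards. The cylinder persists in nearby differentials, so $2i(F,c)=|\Theta(F)(\hat c)|$ for $F$ near $c$. Now $TF=F$ if and only if $i(F,c)=0$. Thus the fixed space of $\tau$ is the hyperplane annihilating $\hat c$. On $q(c,G)$, the real period of a cycle is a fixed multiple of its intersection number with $\hat c$. Therefore this hyperplane is the symplectic complement of $\Theta(c)$, and $\tau$ is a nontrivial transvection in the direction $\Theta(c)$.

Choose a pseudo-Anosov element of $\Gamma_0$ with attracting point in $O$ and repelling point in $U^-$. The compact set $\overline{U^-}\cup T^{-1}\overline{U^-}$ is disjoint from $O$. So a high power $\beta$ of this element satisfies
\[\beta\overline{U^+}\subset O,\qquad \beta^{-1}(\overline{U^-}\cup T^{-1}\overline{U^-})\subset U^-.\]
Then $\beta$ and $T\beta$ belong to $\cS_0$, and $\rho(T\beta)\rho(\beta)^{-1}=\tau$.

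The Lie algebra of any algebraic group containing $\tau$ contains $v\otimes\omega(v,\cdot)$, where $v=\Theta(c)$. As $c$ varies, the directions of these vectors are dense in an open set. Hence finitely many of the maps $v\otimes\omega(v,\cdot)$ span $\mathfrak{sp}(V)\cong{\rm Sym}^2V$. Let $\Sigma$ consist of the corresponding elements $\beta$ and $T\beta$.
\end{proof}

The Zariski closure of a semigroup of invertible matrices is a group. So $\rho(\cS_0)$ itself is Zariski dense.

\section{Galois groups and real roots}\label{galois}

We next study random products in $\cS$. All estimates have to be uniform in certain fixed factors, whose size is not controlled.

Consider a property of the characteristic polynomial of $\rho(\phi)$. Say that a finite set $W\subset\cS$ \emph{enforces} this property if there are $C_0,c_0>0$ such that the following holds for all $k$ and all $b_1,\dots,b_k\in\cS$. If $w_1,\dots,w_k$ are independent and uniform in $W$, then
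\begin{equation}\label{product}
w_1b_1w_2b_2\cdots w_kb_k
\end{equation}
fails the property with probability at most $C_0e^{-c_0k}$.

If $W$ enforces a property, then so does $pW$ for $p\in\cS$, by cyclic permutation of the factors. So does every finite set $W'$ with $W\subset W'\subset\cS$. Indeed, outside an event of exponentially small probability, a fixed proportion of the letters lie in $W$. Condition on their positions and on the other letters, and absorb the latter into the $b_i$.

\begin{lemma}\label{sieve}
Some finite subset of $\cS_0$ enforces that the characteristic polynomial is irreducible with Galois group $\cW$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be as in Proposition \ref{dense}. Pick $\psi\in\cS_0$ and put $W=\{\psi\}\cup\Sigma\psi$. The product (\ref{product}) becomes $\sigma_1b_1'\cdots\sigma_kb_k'$, with $\sigma_i$ uniform in $\{1\}\cup\Sigma$ and $b_i'=\psi b_i$.

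Let $r$ range over the square free integers whose prime factors are all sufficiently large. By strong approximation \cite{MVW84}, the reduction of $\rho(\Sigma)$ generates $G_r=\prod_{p|r}Sp(2d,\mathbb{F}_p)$. By \cite[Theorem 1]{SV12}, the resulting Cayley graphs form a family of expanders. As our averaging set contains the identity, averaging over $\{1\}\cup\Sigma$ has norm at most some $\theta<1$, independent of $r$, on the functions of mean zero in $\ell^2(G_r)$. Translation by $\rho(b_i')$ is unitary. Therefore the probability that the product reduces into a set $A\subset G_r$ differs from $\sharp A/\sharp G_r$ by at most $\theta^k(\sharp G_r)^{1/2}$.

Suppose that an element of $Sp(2d,\mathbb{F}_p)$ has distinct eigenvalues. They form $d$ pairs $\{t,t^{-1}\}$, and the action of Frobenius on them defines a conjugacy class in $\cW$, its \emph{type}. The proportion of elements of a given type $\mathcal{C}$ tends to $\sharp\mathcal{C}/\sharp\cW$ as $p\to\infty$ \cite[Section 4]{JKZ13}.

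Fix $\mathcal{C}$, and count the primes $p\in[P,2P]$ modulo which the product has type $\mathcal{C}$. Apply the above estimate for $r=p$ and $r=pp'$. By Chebyshev's inequality, the count vanishes with probability
\[O\bigl(P^{-1}\log P+\theta^k(2P)^{4d^2}\bigr).\]
This is exponentially small if $P=e^{\epsilon k}$ with $\epsilon>0$ small. If every type occurs, then the Galois group meets every conjugacy class of $\cW$. By Jordan's lemma it equals $\cW$, which is transitive on the roots.
\end{proof}

To obtain real roots we use a counting lemma, which is needed again in Section \ref{random}. It plays the role of the pivoting argument of Gou\"ezel \cite{G22}.

\begin{lemma}\label{delete}
Attach independent random variables to points $1,\dots,k$ placed in this order on a circle. For $i\neq j$, let an event ``$i$ is linked to $j$'' be given which depends only on the variables on the closed arc from $i$ to $j$. Assume that it fails with conditional probability at most $10^{-4}$, whatever the values on the open arc are.

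As long as some remaining point $i$ is not linked to the next remaining point $j\neq i$, delete both points, choosing the smallest such $i$. Then fewer than $k/2$ points survive with probability at most $(3/10)^k$.
\end{lemma}
\begin{proof}
The arcs of the deleted pairs are nested or disjoint. Such a family is determined by its sets of initial and terminal points, so there are at most $3^k$ families. Fix a family with more than $k/4$ arcs, and examine its arcs in order of increasing length. The endpoints of an arc do not lie on any earlier arc. So each link fails with conditional probability at most $10^{-4}$, and all of them fail with probability at most $10^{-k}$.
\end{proof}

\begin{lemma}\label{real}
Some finite subset of $\cS_0$ enforces that the roots of the characteristic polynomial have pairwise distinct absolute values.
\end{lemma}
\begin{proof}
A matrix is \emph{proximal} if it has a simple eigenvalue which strictly dominates all others in absolute value. An element of $Sp(V)$ which is proximal in each of the $d$ fundamental representations has eigenvalues of pairwise distinct absolute values. Since we may take unions, it suffices to enforce proximality in one such representation $E$. Let $N=\dim E$, and fix a Euclidean norm on $E$.

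Being Zariski dense, $\rho(\cS_0)$ contains an element $\rho(\beta)$ which is proximal on $E$ \cite{BL93}. Its normalized even powers converge to a map $x\otimes f$ of rank one. Let $M=2\cdot10^4N$. The representations $E$ and $E^*$ of the connected group $Sp(V)$ are irreducible. Hence we can choose $p_j,p_j'\in\cS_0$ for $j\leq M$ such that any $N$ of the vectors $x_j=p_jx$ are independent, and likewise any $N$ of the forms $f_j=f\circ p_j'$. Rescale these vectors and forms to have norm one.

By compactness there is $\epsilon\in(0,1)$ with the following two properties. For an endomorphism $A$, fewer than $N$ indices $j$ satisfy $\Vert Ax_j\Vert<\sqrt\epsilon\Vert A\Vert$. For a vector $v$, fewer than $N$ indices $i$ satisfy $|f_i(v)|<\sqrt\epsilon\Vert v\Vert$. So for every $A$, the inequality
\begin{equation}\label{link}
|f_i(Ax_j)|\geq\epsilon\Vert A\Vert
\end{equation}
fails for at most a proportion $10^{-4}$ of the pairs $(i,j)$.

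Let $W$ consist of the elements $p_j\beta^{2\ell}p_j'$. For large $\ell$, a scalar multiple of the $j$-th of them is within a prescribed $\eta>0$ of $x_j\otimes f_j$. Call two letters of the product (\ref{product}) linked if (\ref{link}) holds for the form of the first, the vector of the second, and the cyclic product $A$ of the factors strictly between them. Lemma \ref{delete} applies. For $k\geq4$, outside an event of probability $(3/10)^k$, the product is conjugate to $y_1A_1\cdots y_rA_r$, where each $y_i\in W$ is linked to the cyclically next one.

Let $x'$ and $x''$ be the vectors of $y_i$ and $y_{i+1}$. By (\ref{link}), the projective map $y_iA_i$ sends the ball of radius $\epsilon/2$ about $[x'']$ into a ball of radius $O(\eta/\epsilon)$ about $[x']$, with derivative of norm $O(\eta/\epsilon^2)$. For small $\eta$, the product therefore has a fixed point in projective space at which its derivative has norm less than one. Thus it is proximal.
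\end{proof}

\section{Markers in the curve graph}\label{markers}

The aim of this section is to recognize factorizations of the form (\ref{product}) in an arbitrary element of $\Gamma$.

Each fixed point in $\PMF$ of a pseudo-Anosov element has virtually cyclic stabilizer \cite{MP89}. Since $\Gamma_0$ is torsion free, every pseudo-Anosov element of $\Gamma_0$ lies in a unique maximal cyclic subgroup of $\Gamma_0$. This subgroup is the stabilizer in $\Gamma_0$ of either fixed point, and also of the unordered pair.

\begin{lemma}\label{alphabet}
There are a set $W\subset\cS_0$ with $3\leq\sharp W<\infty$ and a pseudo-Anosov generator $\alpha$ of a maximal cyclic subgroup of $\Gamma_0$ with the following properties.
\begin{enumerate}
\item The product (\ref{product}) fails to be full with probability at most $C_0e^{-c_0k}$, where $C_0,c_0>0$ do not depend on $k$ or on $b_1,\dots,b_k\in\cS$.
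\item The attracting and repelling points $F^\pm$ of $\alpha$ lie in $U^\pm$.
\item $W\cap\langle\alpha\rangle=\emptyset$, and $\alpha^iw\alpha^j=w'$ with $w,w'\in W$ implies $i=j=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W'$ be the union of the sets from Lemmas \ref{sieve} and \ref{real}. By Lemma \ref{rep}, the set $pW'$ satisfies (1) for every $p\in\cS_0$. Infinitely many maximal cyclic subgroups have a generator satisfying (2), and any two of them intersect trivially. Choose $\alpha$ such that $w^{-1}w'\notin\langle\alpha\rangle$ for distinct $w,w'\in W'$.

Choose a nonempty open set $O\subset U^+$ with $\alpha^iO\cap O=\emptyset$ for all $i\neq0$. A high power $p$ of a suitable pseudo-Anosov element lies in $\cS_0$ and maps $U^+$ into $O$. Put $W=pW'$. Then $wF^+\in O$ for $w\in W$, so $w\notin\langle\alpha\rangle$. If $\alpha^iw\alpha^j=w'$, then evaluation at $F^+$ gives $i=0$. The choice of $\alpha$ now gives $j=0$.
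\end{proof}

We fix $W$ and $\alpha$ from now on. The curve graph $(X,d_X)$ is hyperbolic, and $\alpha$ acts on it loxodromically \cite{MM99}, with fixed points $\xi^\pm\in\partial X$. We need two further facts.
\begin{enumerate}
\item[(a)] A sequence of curves converging to $\xi^\pm$ converges to $F^\pm$ in $\PMF$. This follows from Klarreich's description of $\partial X$ \cite{K99} and unique ergodicity of $F^\pm$. In particular $w\xi^+\neq\xi^-$ for $w\in W$, because $wF^+\in U^+$.
\item[(b)] For every $r$, the intersections of the $r$-neighborhoods of two orbits $u\langle\alpha\rangle o$ and $u'\langle\alpha\rangle o$ have uniformly bounded diameter, provided that $u\langle\alpha\rangle$ and $u'\langle\alpha\rangle$ are distinct cosets in $\Gamma_0$. Here $o\in X$ is a base vertex. This follows from weak proper discontinuity \cite{BF02}.
\end{enumerate}

Inside distances and Gromov products we write $a$ for the vertex $ao$. We put $|a|=d_X(o,ao)$ and $(x|y)=(x|y)_o$. Let $\delta$ be such that $(x|z)\geq\min\{(x|y),(y|z)\}-\delta$ on $X\cup\partial X$. Recall that Gromov products are $1$-Lipschitz in the base point, and that $(x|y)_z+(x|z)_y=d_X(y,z)$ for $x,y,z\in X$. Define
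\[s(a)=(a|\xi^+),\qquad e(a)=(a^{-1}|\xi^-).\]
These numbers are at most $|a|$. They measure for how long $a$ starts and ends like a positive power of $\alpha$. Call $a$ \emph{$L$-aligned} if $s(a)\geq L$ and $e(a)\geq L$.

\begin{lemma}\label{aligned}
There is $L_0$ such that every $L_0$-aligned element belongs to $\cS$.
\end{lemma}
\begin{proof}
Let $U'$ be a neighborhood of $F^+$ with closure in $U^+$. By (a), there is $t$ such that a curve $c$ lies in $U'$ if $(c|\xi^+)\geq t$, and in $U^-$ if $(c|\xi^-)\geq t$. Let $a$ be $L_0$-aligned with $L_0>2t+2\delta$.

A curve $c\in U^+$ satisfies $(c|\xi^-)<t$, and hence $(c|a^{-1})\leq t+\delta$. Thus $(a|ac)\geq|a|-t-\delta$, and so $(ac|\xi^+)\geq t$. As curves are dense in $U^+$, we get $a\overline{U^+}\subset\overline{U'}\subset U^+$. The argument for $a^{-1}$ is symmetric.
\end{proof}

\begin{lemma}\label{join}
Let $P,P'\subset\Mod(S)$ be finite. Assume that the points $p^{-1}\xi^-$ $(p\in P)$ are distinct, and that the points $p'\xi^+$ $(p'\in P')$ are distinct. Then there is $K$ with the following property. If $b,b'$ are $L$-aligned with $L\geq K$, and $z\in\Mod(S)$ is arbitrary, then $bpzp'b'$ is $(L-K)$-aligned for all but at most $\sharp P+\sharp P'$ pairs $(p,p')$.
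\end{lemma}
\begin{proof}
We have $(p^{-1}b^{-1}|p^{-1}\xi^-)\geq L-|p|$. So for large $L$, the pairwise Gromov products of the points $p^{-1}b^{-1}$ are bounded by a number $K_1$ depending only on $P$. Hence for each $p'$, at most one $p$ satisfies $(p^{-1}b^{-1}|zp'b')>K_1+\delta$.

For the other pairs we have $(bp|bpzp'b')\geq|bp|-K_1-\delta$. This gives $s(bpzp'b')\geq L-|p|-K_1-2\delta$. In the same way, for each $p$ the estimate for $e$ fails for at most one $p'$.
\end{proof}

By Lemma \ref{alphabet}(3), the lemma applies to $P=P'=W$. Since the $\Gamma_0$-orbits of $\xi^\pm$ are infinite, every coset of $\Gamma_0$ contains admissible sets $P$ and $P'$ of any finite size.

\begin{definition}
A \emph{marker of level $L$} for a pair $(x,y)\in\Gamma\times\Gamma$ is a pair $(u,w)\in\Gamma_0\times W$ with
\[e(x^{-1}u)\geq L\quad\text{and}\quad s((uw)^{-1}y)\geq L.\]
Its \emph{position} is $d_X(x,u)$. A marker of $\phi\in\Gamma$ is a marker for $(1,\phi)$.
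\end{definition}

So a marker of $\phi$ is a factorization $\phi=uwv$ with $e(u),s(v)\geq L$. Markers for pairs are equivariant under left translation by $\Gamma_0$.

\begin{lemma}\label{spacing}
There is $C>0$ such that the following holds.
\begin{enumerate}
\item If $w\in W$ and $e(a),s(b)\geq C$, then
\[|awb|\geq|a|+|b|-C,\quad s(awb)\geq s(a)-C,\quad e(awb)\geq e(b)-C.\]
\item Let $(u,w)\neq(u',w')$ be markers of level $C$ for $(x,y)$, at positions $t\leq t'$. Put $s_1=s((uw)^{-1}y)$, $e_2=e(x^{-1}u')$ and $a=(uw)^{-1}u'$. Then
\[t'-t\geq\max\{1,s_1-C\},\quad s(a)\geq s_1-C,\quad e(a)\geq e_2-C.\]
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, $O(1)$ denotes a bound which does not depend on $C$.

Since $w\xi^+\neq\xi^-$, we have $(a^{-1}|wb)=O(1)$ once $e(a)$ and $s(b)$ are large. So a geodesic from $o$ to $awbo$ passes within $O(1)$ of $ao$ and of $awo$. This gives (1).

For (2), let $\gamma$ be a unit speed geodesic from $x$ to $y$, extended by constants beyond its endpoints. By the above, $\gamma(t)$ is within $O(1)$ of $u$ and of $uw$. On the interval of length $e(x^{-1}u)$ ending at $t$, the geodesic stays within $O(1)$ of the orbit of $u\langle\alpha\rangle$. On the interval of length $s_1$ starting at $t$, it stays within $O(1)$ of the orbit of $uw\langle\alpha\rangle$. There are two similar intervals at $t'$. By (b), there is $D\geq1$ such that two of these four intervals can overlap in length at least $D$ only if their cosets agree. Take $C\geq2D$.

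If $t'-t\leq D$, then $u\langle\alpha\rangle=u'\langle\alpha\rangle$ and $uw\langle\alpha\rangle=u'w'\langle\alpha\rangle$. Lemma \ref{alphabet}(3) then shows that the markers coincide. So $t'-t>D$.

If $t+s_1\geq t'+D$, then the interval starting at $t$ overlaps both intervals at $t'$ in length at least $D$. This gives $w'\in\langle\alpha\rangle$, which is impossible. Hence $t'-t\geq s_1-D$, and by symmetry $t'-t\geq e_2-D$.

Finally, $(u'|y)_{uw}=t'-t+O(1)$, and therefore
\[s(a)=(u'|uw\xi^+)_{uw}\geq\min\{t'-t,s_1\}-O(1).\]
The estimate for $e(a)$ is symmetric.
\end{proof}

In particular, a pair has only finitely many markers of level $C$, and their positions are distinct integers.

\section{Random walks}\label{random}

Theorem \ref{walks} now follows from a second application of Lemma \ref{delete}.

\begin{proof}[Proof of Theorem \ref{walks}]
Let $\Gamma$ be generated by the support of $\mu$, and let $r$ be the period of the walk. The length of a positive word modulo $r$ defines a homomorphism $\Gamma\to\Z/r\Z$. Choose $\Gamma_0$ in its kernel. Then every finite subset of $\Gamma_0$ lies in the support of some convolution power of $\mu$.

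Choose $P,P'\subset\Gamma_0$ as in Lemma \ref{join}, each with $2\cdot10^4$ elements. By Lemmas \ref{aligned} and \ref{join}, there is $\ell$ such that for every $z$ we have $\alpha^\ell pzp'\alpha^\ell\in\cS$ for all but a proportion $10^{-4}$ of the pairs $(p,p')$. Let $\nu$ be the law of
\[p'\alpha^\ell w\alpha^\ell p,\]
where $p'\in P'$, $w\in W$ and $p\in P$ are independent and uniform. For some $M$ and some $\kappa>0$, we can write $\mu^{*M}=\kappa\nu+(1-\kappa)\nu'$ with a probability measure $\nu'$.

Divide the walk into blocks of length $M$ and a remainder. Outside an event of exponentially small probability, the number $k$ of blocks drawn from $\nu$ is at least $\kappa n/2M$. Condition on their locations and on all other increments. There remain $k$ independent triples $(p_i',w_i,p_i)$.

Say that $i$ is linked to $j$ if $\alpha^\ell p_izp_j'\alpha^\ell\in\cS$, where $z$ is the cyclic product of all increments strictly between the two blocks. By Lemma \ref{delete}, with exponentially high probability at least $k/2$ blocks survive.

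Changing the letters $w_i$ of the survivors does not affect any link tested during the deletion procedure. Hence, given the set of survivors and all other data, these letters are independent and uniform. The position of the walk is conjugate to a product (\ref{product}) in these letters, with all $b_i\in\cS$. Lemma \ref{alphabet}(1) completes the proof.
\end{proof}

\section{Thin sets}\label{thin}

In this section we cover $\Gamma$ by cubes $W^N$, and we show that the set of elements which are not full expands in each cube. Fix a number $L$ which is large compared with $C$, with $L_0$, with the constant $K$ of Lemma \ref{join} for $P=P'=W$, and with all additive errors below which depend only on $\delta$, $\alpha$ and $W$. Put $L_1=L+4C$.

Let $(u_1,w_1),\dots,(u_N,w_N)$ be all markers of level $L$ of $\phi\in\Gamma$, ordered by position. Write
\[\phi=a_0w_1a_1\cdots w_Na_N,\quad\text{where } u_i=a_0w_1\cdots a_{i-1}.\]
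By Lemma \ref{spacing}(2), we have $e(a_{i-1}),s(a_i)\geq L-C$ for $1\leq i\leq N$. For $x\in W^N$ put
\[\phi(x)=a_0x_1a_1\cdots x_Na_N=u_i(x)\,x_i\,v_i(x).\]
Then $u_i(x)\in\Gamma_0$. Lemma \ref{spacing}(1) and induction give
\begin{equation}\label{stable}
e(u_i(x))\geq e(a_{i-1})-C,\qquad s(v_i(x))\geq s(a_i)-C.
\end{equation}
The errors do not accumulate, since each step only uses that the previous value is at least $C$. Thus the pairs $(u_i(x),x_i)$ are markers of $\phi(x)$ of level $L-2C$, with increasing positions. We call them \emph{standard}.

\begin{lemma}\label{cube}
\begin{enumerate}
\item The map $x\mapsto\phi(x)$ is injective.
\item Every marker of $\phi(x)$ of level $L+2C$ is standard.
\item If the $i$-th standard marker has level $L_1$ for one $x$, then it has level $L+2C$ for all $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\phi(x)=\phi(y)$ with $x\neq y$, then the first coordinate where they differ gives two markers at the same position. This proves (1).

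For (2), suppose that $(u,w)$ is a marker of level $L+2C$ which is not standard. Let $i$ be the number of standard markers before it. Then $(u,w)$ defines a factorization $a_i=bwb'$. By Lemma \ref{spacing}(2), we have $e(b),s(b')\geq L+C$. Moreover $s(b)\geq L-3C$ if $i>0$, and $e(b')\geq L-3C$ if $i<N$. By Lemma \ref{spacing}(1), this factorization of $a_i$ defines a marker of $\phi$ of level $L$, at a position different from those of all $(u_j,w_j)$. This is a contradiction.

In (3), Lemma \ref{spacing}(2) gives $e(a_{i-1}),s(a_i)\geq L+3C$. Now use (\ref{stable}).
\end{proof}

A \emph{move} replaces $uwv$ by $uw'v$, where $u\in\Gamma_0$, $w,w'\in W$ and $e(u),s(v)\geq L+2C$. Moves are reversible, so they partition $\Gamma$ into \emph{classes}. By Lemma \ref{cube}(2), the class of $\phi$ is contained in the cube $\{\phi(x)\mid x\in W^N\}$.

A \emph{$k$-dimensional subcube} of $W^N$ is obtained by fixing all but $k$ coordinates. Call $E\subset W^N$ \emph{$(C_1,c_1)$-thin} if for every $k$, its density in every $k$-dimensional subcube is at most $C_1e^{-c_1k}$.

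\begin{lemma}\label{isthin}
There are $C_1\geq1$ and $c_1>0$, independent of $\phi$, such that the set of $x\in W^N$ for which $\phi(x)$ is not full is $(C_1,c_1)$-thin.
\end{lemma}
\begin{proof}
On a $k$-dimensional subcube, $\phi(x)$ has the form $b_0y_1b_1\cdots y_kb_k$ with independent uniform letters $y_i$. By Lemma \ref{spacing}(1), the elements $b_1,\dots,b_{k-1}$ are $(L-2C)$-aligned, so they lie in $\cS$. It remains to control the cancellation between $b_k$ and $b_0$. Put $z_0=b_kb_0$ and
\[z_j=b_{k-j}y_{k-j+1}z_{j-1}y_jb_j\qquad(1\leq j\leq k/4).\]
Then $\phi(x)$ is conjugate to $y_{j+1}b_{j+1}\cdots y_{k-j}z_j$.

Reveal the pairs $(y_j,y_{k-j+1})$ one after the other. By Lemmas \ref{join} and \ref{aligned}, at each step we have $z_j\in\cS$ with conditional probability at least $1-2/\sharp W\geq1/3$. So with exponentially high probability this happens for some $j\leq k/4$. At the first such $j$, at least $k/2$ letters are still unrevealed, and Lemma \ref{alphabet}(1) applies.
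\end{proof}

The following combinatorial statement replaces independence in the proof of Theorem \ref{balls}. Its first step is a variant of the pinning argument for entropy \cite{Mo08,RT12}.

\begin{proposition}\label{expand}
Given $W$, $C_1$, $c_1$ and numbers $\beta\in(0,1)$ and $R>1$, there is $\gamma>0$ such that the following holds for all large $N$. Let $E\subset W^N$ be nonempty and $(C_1,c_1)$-thin. For each $x\in E$, let $J(x)$ be a set of at least $\beta N$ coordinates. Let $E_j$ be the set of points obtained from some $x\in E$ by changing $j$ coordinates in $J(x)$. Then for some $j\geq\gamma N$,
\[\sharp E_j\geq R^j\,\sharp E.\]
\end{proposition}
\begin{proof}
Put $Q=\sharp W$, $\kappa=\beta/(2^{13}QR)$ and $c_2=\kappa Q(1-e^{-c_1})$. Choose an integer $A\geq 4\log Q/(\kappa c_2)$. Let $Y$ be uniform in $E$, and let $H$ denote Shannon entropy.

\emph{Step 1: Nearly independent coordinates.} Let $h_l$ be the average of $H(Y_i\mid Y_{I^c})$ over all sets $I$ of $l$ coordinates and all $i\in I$. Then $0\leq h_1\leq\dots\leq h_N\leq\log Q$. For a set $I$ of coordinates put
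\[\Delta(I)=\sum_{i\in I}H(Y_i\mid Y_{I^c})-H(Y_I\mid Y_{I^c}).\]
By the chain rule, the average of $\Delta(I)$ over the sets of size $k$ is $\sum_{l\leq k}(h_k-h_l)$.

Consider $k_r=A^r\lfloor N/A^A\rfloor$ for $0\leq r\leq A$. For some $r\geq1$ we have $h_{k_r}-h_{k_{r-1}}\leq A^{-1}\log Q$. Let $k=k_r$, and let $I$ be a uniform set of size $k$, independent of $Y$. Splitting the sum at $k_{r-1}$ gives
\[\mathbb{E}\Delta(I)\leq\frac{2k\log Q}{A}\leq\frac{\kappa c_2k}{2},\qquad k\geq\frac{N}{2A^A}.\]

\emph{Step 2: Rare letters.} Fix $I$ and a value $y$ of $Y_{I^c}$. Let $\nu$ be the conditional law of $Y_I$, and let $\pi$ be the product of its marginals. Call $i\in I$ \emph{spread} if its marginal gives mass at least $\kappa$ to every letter. For every other $i\in I$, choose a letter $r_i=r_i(I,y)$ of mass less than $\kappa$. Let $\sigma$ be the number of spread coordinates.

A spread marginal is a mixture in which the uniform law has weight $\kappa Q$. Condition on the set of coordinates where this uniform component is used, and on the values of all other coordinates. Thinness then gives
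\[\pi\{z\mid(z,y)\in E\}\leq C_1(1-c_2)^\sigma\leq C_1e^{-c_2\sigma}.\]
The measure $\nu$ is supported on this set. So its relative entropy with respect to $\pi$ is at least $c_2\sigma-\log C_1$. The average of this relative entropy over $y$ is $\Delta(I)$. By Step 1, $\mathbb{E}\sigma\leq\kappa k$ for large $N$.

Let $\tau$ be the number of $i\in I$ which are not spread and satisfy $Y_i=r_i$. Then $\mathbb{E}\tau\leq\kappa k$. By Markov's inequality, $\sigma+\tau\leq8\kappa k$ with probability at least $3/4$. By Chebyshev's inequality, $\sharp(I\cap J(Y))\geq\beta k/2$ with probability at least $3/4$ for large $N$. So we can fix $I$ such that both inequalities hold on a set $E'\subset E$ with $\sharp E'\geq\sharp E/2$.

\emph{Step 3: Counting.} Let $j=\lceil\kappa k\rceil$. Each $x\in E'$ has at least $\beta k/4$ coordinates $i\in I\cap J(x)$ which are not spread and satisfy $x_i\neq r_i$. Replace $x_i$ by $r_i$ in $j$ of these coordinates. There are at least $(\beta/8\kappa)^j$ ways to do so, and each gives a point $x'\in E_j$.

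The point $x'$ determines $y$, and hence the letters $r_i$. It agrees with them in at most $8\kappa k+j\leq9j$ coordinates. So it arises in at most $2^{9j}Q^j$ ways. We conclude that
\[\sharp E_j\geq\frac12\Bigl(\frac{\beta}{2^{12}\kappa Q}\Bigr)^j\sharp E\geq R^j\,\sharp E.\]
This proves the proposition with $\gamma=\kappa/2A^A$.
\end{proof}

\section{Counting in Cayley graphs}\label{counting}

We now fix a finite symmetric generating set of $\Gamma$, with word length $\Vert\cdot\Vert$, and put $b=\sharp B(1)$. To apply Proposition \ref{expand}, we show that most elements have many markers, and that most markers can be changed at bounded cost in word length.

\begin{lemma}\label{near}
For every $T\geq1$ there is an integer $D$ with the following property. Let $x_0,\dots,x_r$ be an edge path in the Cayley graph. To all but at most $r/T$ of the markers $(u,w)$ of level $L$ for $(x_0,x_r)$, one can assign times $t$, nondecreasing in the position, such that $\Vert u^{-1}x_t\Vert\leq D$.
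\end{lemma}
\begin{proof}
The function $f(t)=(x_t|x_r)_{x_0}$ runs from $0$ to $d_X(x_0,x_r)$. Consider a marker at position $p$. Let $t$ be the first time with $f(t)\geq p+L/3$, and let $t'$ be the last earlier time with $f(t')\leq p-L/3$. By Lemma \ref{spacing}, these times exist, and the intervals $(p-L/3,p+L/3)$ of different markers are disjoint. So the sets of times strictly between $t'$ and $t$ are disjoint as well. Hence $t-t'\leq T+1$ for all but at most $r/T$ markers.

Changing base points gives
\begin{align*}
(x_t|x_r)_{uw}&\geq f(t)-d_X(x_0,uw)\geq L/3-O(1),\\
(x_{t'}|x_0)_u&\geq d_X(x_0,x_r)-f(t')-d_X(x_r,u)\geq L/3-O(1).
\end{align*}
As $L$ is large, $(u,w)$ is a marker of level $C$ for $(x_{t'},x_t)$. Modulo $\Gamma_0$ there are only finitely many pairs at word distance at most $T+1$, and each of them has finitely many such markers. So $u^{-1}x_t$ lies in a finite set depending only on $T$.
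\end{proof}

To compare the markers of a path with those of its pieces, we use an $\ell^1$-valued quasi-cocycle. The construction is in the spirit of \cite{H08,HO13}.

\begin{lemma}\label{cocycle}
There are constants $L_2\geq L_1$ and $C_2$, and functions $\chi(x,y):\Gamma_0\times W\to[-1,1]$ for $x,y\in\Gamma$, with the following properties.
\begin{enumerate}
\item $\chi(y,x)=-\chi(x,y)$.
\item $\chi(x,y)$ is positive only at markers of level $L_1$ for $(x,y)$, and it equals $1$ at those of level $L_2$.
\item $\Vert\chi(x,y)+\chi(y,z)+\chi(z,x)\Vert_{\ell^1}\leq C_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For small $\epsilon_0>0$, the chain construction of visual metrics \cite[III.H.3]{BH99} gives a symmetric function on $X\cup\partial X$ which satisfies the triangle inequality and is comparable to $e^{-\epsilon_0(x|y)}$. Compose the distance to $\xi^\pm$ with a Lipschitz cutoff. We obtain $\psi^\pm:X\to[0,1]$ and $L_2$ such that $\psi^\pm(x)=0$ if $(x|\xi^\pm)<L_1$, $\psi^\pm(x)=1$ if $(x|\xi^\pm)\geq L_2$, and $|\psi^\pm(x)-\psi^\pm(y)|=O(e^{-\epsilon_0(x|y)})$. Define
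\[\chi(x,y)(u,w)=\psi^-(u^{-1}x)\psi^+((uw)^{-1}y)-\psi^-(u^{-1}y)\psi^+((uw)^{-1}x).\]
Since $w\xi^+\neq\xi^-$ and $L$ is large, at most one of the two terms is nonzero. This gives (1) and (2).

At $(u,w)$, both $\chi(x,y)-\chi(x,z)$ and $\chi(y,z)=\chi(y,z)-\chi(y,y)$ are $O(e^{-\epsilon_0(y|z)_u})$. By symmetry, the value of the sum in (3) at $(u,w)$ is $O(e^{-\epsilon_0M})$, where $M$ is the largest of $(y|z)_u$, $(x|z)_u$ and $(x|y)_u$.

For a marker for $(x,y)$ at position $p$, we have
\[(y|z)_u\geq(y|z)_x-p,\qquad (x|z)_u\geq p-(y|z)_x-O(1).\]
Positions are distinct integers, so the total contribution of these markers is bounded by a geometric series. The same holds for the other five ordered pairs, and the sum vanishes elsewhere.
\end{proof}

The next proposition is a growth gap of the kind studied in \cite{DY26}. Counting by insertion of pseudo-Anosov segments is used in \cite{Y20,C24}. We give a proof of the precise form we need.

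\begin{proposition}\label{many}
There is $\epsilon>0$ such that all but an exponentially small proportion of the elements of $B(n)$ have at least $\epsilon n$ markers of level $L_1$.
\end{proposition}
\begin{proof}
Since $\frac1n\log\sharp B(n)$ has a positive limit, we may discard $B(n/2)$. For small $\epsilon>0$, let $\mathcal{A}$ be the set of remaining elements with fewer than $\epsilon n$ markers of level $L_1$. For each $\phi\in\mathcal{A}$, fix a geodesic $1=\phi_0,\dots,\phi_r=\phi$ in the Cayley graph. Choose $k\geq1$ cutting times $0=t_0<t_1<\dots<t_k<t_{k+1}=r$, and put $y_i=\phi_{t_i}$.

\emph{Step 1: The pieces have few markers.} Let $\mathcal{M}$ be the set of pairs $(i,\zeta)$ such that $\zeta$ is a marker of level $L_2$ for $(y_i,y_{i+1})$. We claim that
\begin{equation}\label{pieces}
\sharp\mathcal{M}\leq3\epsilon n+O_\epsilon(k).
\end{equation}

Let $D$ be given by Lemma \ref{near} for $T=2/\epsilon$. Consider the pairs $(i,\zeta)$ for which $\zeta=(u,w)$ is a marker of level $L$ for $(y_i,y_{i+1})$ or for $(y_{i+1},y_i)$. Call such a pair \emph{near} if the $i$-th piece of the geodesic comes within word distance $D$ of $u$, and \emph{far} otherwise. There are at most $\epsilon n$ far pairs.

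The times at which the geodesic is within $D$ of $u$ differ by at most $2D$. So each $\zeta$ belongs to at most $2D+2$ near pairs. Hence there are only $O_\epsilon(k)$ near pairs for which $u$ is within $3D$ of one of $y_1,\dots,y_k$.

Remove these pairs and the far pairs from $\mathcal{M}$. If $(i,\zeta)$ remains, then it is the only near pair involving $\zeta$. After removing at most $\epsilon n$ further pairs, we may assume that $\zeta$ is not involved in a far pair either. Then $\sum_j\chi(y_j,y_{j+1})(\zeta)=1$. On the other hand, Lemma \ref{cocycle} gives
\[\Bigl\Vert\sum_j\chi(y_j,y_{j+1})-\chi(1,\phi)\Bigr\Vert_{\ell^1}\leq C_2k,\]
and $\chi(1,\phi)$ is positive at fewer than $\epsilon n$ points. So at most $\epsilon n+C_2k$ pairs remain. This proves (\ref{pieces}).

\emph{Step 2: Inserting markers.} Let $L_3=L_2+C+\delta$. Apply Lemma \ref{join} to a high power of $\alpha$ and to sets $P,P'$ of three elements in prescribed cosets of $\Gamma_0$. We obtain a finite set $Z\subset\Gamma$, independent of $\epsilon$, which contains elements $f_i\in y_i\Gamma_0$ and $f_i'\in y_{i+1}^{-1}\Gamma_0$ such that
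\[a_i=f_i\,y_i^{-1}y_{i+1}\,f_i'\in\Gamma_0\qquad(0\leq i\leq k)\]
is $(L_3+C)$-aligned. Fix $w\in W$ and put $\psi=a_0wa_1\cdots wa_k$. Then $\Vert\psi\Vert\leq n+K_0k$, with $K_0$ independent of $\epsilon$. By Lemma \ref{spacing}(1), the $k$ displayed letters $w$ define markers of $\psi$ of level $L_3$.

Let $g_i=a_0w\cdots a_{i-1}w\in\Gamma_0$. By Lemma \ref{spacing}(2), every other marker of $\psi$ of level $L_3$ is a marker of level $L_3-C$ for one of the pairs $(g_i,g_ia_i)$. Moving the endpoints of this pair by a bounded amount lowers the level by at most $\delta$, except for a bounded number of markers close to the endpoints. So all but boundedly many are markers of level $L_2$ for $(g_if_i,g_if_iy_i^{-1}y_{i+1})$. This pair is the translate of $(y_i,y_{i+1})$ by $g_if_iy_i^{-1}\in\Gamma_0$. By (\ref{pieces}), $\psi$ has at most $3\epsilon n+D_\epsilon k$ markers of level $L_3$, for some constant $D_\epsilon\geq1$.

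\emph{Step 3: Counting.} Take $k=\lfloor\epsilon n/D_\epsilon\rfloor$, so that $\psi$ has at most $4\epsilon n$ markers of level $L_3$. The element $\psi$, the set of its $k$ inserted markers, and the elements $f_i,f_i'$ determine all $y_i$. Hence they determine $\phi$ and the times $t_i=\Vert y_i\Vert$. Therefore
\[\sharp\mathcal{A}\binom{\lceil n/2\rceil-1}{k}\leq\sharp B(n)\,b^{K_0k}(\sharp Z)^{2k+2}\binom{\lfloor4\epsilon n\rfloor}{k}.\]
For large $n$, this gives $\sharp\mathcal{A}\leq\bigl(9\epsilon b^{K_0}(\sharp Z)^4\bigr)^k\,\sharp B(n)$. Choose $\epsilon$ such that the bracket is at most $1/2$. As $k$ grows linearly with $n$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
Let $\epsilon$ be as in Proposition \ref{many}. It suffices to bound the set $\mathcal{B}$ of elements of $B(n)$ which are not full and have at least $\epsilon n$ markers of level $L_1$. Let $M\geq1$ be such that $|\phi|\leq M\Vert\phi\Vert$ on $\Gamma$. Let $D$ be given by Lemma \ref{near} for $T=2/\epsilon$, and put $K_2=2D+2\max_{w\in W}\Vert w\Vert$.

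Let $\mathcal{C}$ be a class which meets $\mathcal{B}$. Choose $\phi\in\mathcal{C}\cap\mathcal{B}$ and form its cube $W^N$. Then $\epsilon n\leq N\leq Mn$. By Lemmas \ref{cube} and \ref{isthin}, $\mathcal{C}\cap\mathcal{B}$ corresponds bijectively to a $(C_1,c_1)$-thin set $E\subset W^N$.

For $x\in E$, all markers of $\phi(x)$ of level $L_1$ are standard. Apply Lemma \ref{near} to a geodesic from $1$ to $\phi(x)$, and let $J(x)$ be the set of indices of those markers of level $L_1$ which are assigned a time. Then $\sharp J(x)\geq\epsilon n/2\geq\beta N$, where $\beta=\epsilon/2M$.

Suppose that $x'$ is obtained from $x$ by changing $j$ coordinates in $J(x)$. By Lemma \ref{cube}(3), this can be done by moves, so $\phi(x')\in\mathcal{C}$. Let $(u,w)$ and $(u',w')$ be consecutive changed markers of $\phi(x)$, with times $t\leq t'$. The factor $(uw)^{-1}u'$ between them has word length at most $t'-t+2D+\Vert w\Vert$. Adding these estimates and those for the first and the last factor, we get
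\[\Vert\phi(x')\Vert\leq n+K_2j.\]

Apply Proposition \ref{expand} with $R=2b^{K_2}$. For large $n$, we obtain $j=j(\mathcal{C})\geq\gamma\epsilon n$ such that
\[\sharp\bigl(\mathcal{C}\cap B(n+K_2j)\bigr)\geq R^j\,\sharp(\mathcal{C}\cap\mathcal{B}).\]
The classes are disjoint, and $\sharp B(n+K_2j)\leq b^{K_2j}\,\sharp B(n)$. Summing over the classes with a given value of $j$, and then over $j$, yields
\[\sharp\mathcal{B}\leq\sum_{j\geq\gamma\epsilon n}2^{-j}\,\sharp B(n).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{homology}]
Let $\beta\in\Gamma_0$ be pseudo-Anosov, with attracting point in $U^+$ and repelling point in $U^-$. No $\phi\in\Gamma_0$ maps the first point to the second. Indeed, it would then preserve the pair, and so lie in the maximal cyclic subgroup containing $\beta$. By north-south dynamics, $\beta^\ell$ and $\beta^\ell\phi\beta^\ell$ lie in $\cS_0$ for large $\ell$. Thus $\cS_0$ generates the finitely generated group $\Gamma_0$, whose image in $Sp(2g,\Z)$ has finite index.

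So Proposition \ref{dense} holds with the action on homology in place of $\rho$. This is all that Section \ref{galois} uses about the integral symplectic representation $\rho$. The later sections use only that being full is invariant under conjugation and satisfies Lemma \ref{alphabet}(1). The proof of Theorem \ref{balls} therefore applies to the property in Theorem \ref{homology}.
\end{proof}

\end{document}
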